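\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amssymb,hyperref}
\usepackage{enumitem}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\oR}{\overline{\mathbb{R}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ONE}{\mathbf{1}}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The blow-up set for critical gKdV]{The blow-up set for the critical generalized Korteweg-de Vries equation at arbitrary mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite time blowup for the mass critical generalized Korteweg-de~Vries equation in the energy space, with no assumption on the size, decay or shape of the solution.
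We prove that the blow-up set, seen in $[-\infty,+\infty]$, has finitely many connected components, that each of them carries at least the mass of the soliton, and that the solution converges strongly in $L^2$ elsewhere.
Next, we characterize finite point blowup. If the kinetic energy is integrable in time, the mass density converges to a function plus finitely many Dirac masses. Otherwise, a universal amount of mass escapes to $+\infty$, at a speed for which we give a sharp lower bound.
Last, we prove that the mass concentrated at an isolated blow-up point $+\infty$ is either exactly the soliton mass, the blow-up profile being then the soliton, or at least twice that mass.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setting}
We consider real-valued solutions of the critical generalized Korteweg-de Vries equation (gKdV)
\begin{equation}\label{gkdv}
u_t+(u_{xx}+u^5)_x=0,\quad (t,x)\in\RR\times\RR .
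\end{equation}
The flow conserves the mass and the energy
\[
M=\int u^2,\qquad E(u)=\frac12\int u_x^2-\frac16\int u^6,
\]
and the mass is invariant by the scaling $u\mapsto\lambda^{\frac12}u(\lambda^3t,\lambda x)$.
By \cite{KPV}, any $u_0\in H^1$ generates a maximal solution $u\in\cC([0,T),H^1)$, and if $T<\infty$ then $\|u_x(t)\|_{L^2}\to\infty$ as $t\uparrow T$. In that case, we call $u$ a \emph{blow-up solution}.

The soliton $Q(x-t)$, where $Q(x)=(3\sech^2(2x))^{1/4}$, has zero energy and mass
\[
\mu_Q=\int Q^2=\frac{\sqrt3}2\,\pi .
\]
The sharp Gagliardo-Nirenberg inequality \cite{We83}
\begin{equation}\label{GN}
\frac13\int v^6\le\Big(\frac{\int v^2}{\mu_Q}\Big)^2\int v_x^2
\end{equation}
shows that blow-up solutions have mass $M\geq\mu_Q$.

\subsection{Blowup close to solitons}
For $M$ slightly above $\mu_Q$, negative energy forces blowup in finite or infinite time \cite{Me}, and $Q$ is the only blow-up profile \cite{MM00,MM02}.
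The stable regime, the minimal mass solution and a family of exotic regimes are described in \cite{MMR1,MMR2,MMR3}, and solutions with several bubbles are constructed in \cite{CM,LY}. In these examples the bubbles leave every compact set.

Martel and Pilod \cite{MP1} discovered that a bubble can also collapse at a finite point, with the rate $\|u_x(t)\|_{L^2}\sim(T-t)^{-2/5}$. They later obtained all the exponents in $(\frac37,\frac12)$, see \cite{MP2}.
For a single bubble, position and scale are tied by a modulation law, and this makes the exponent $\frac12$ the borderline between blowup at a finite point and blowup at infinity \cite[Section 1.4]{MP1}.

\subsection{Large solutions}
The scattering conjecture below the mass $\mu_Q$ was recently proved in \cite{ZLL} and in \cite{Sc}; the latter work also treats masses slightly above $\mu_Q$.
For larger masses, it is known that blowup is accompanied by concentration of mass in moving windows \cite{KPV2,Pi}.
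Such results do not control the motion of the windows or their number, and they say nothing on the solution outside them.
There is no modulation law to rely on, since the objects which may concentrate are not classified.

\subsection{Main results}
Let $u$ be a blow-up solution. We work in $\oR=[-\infty,+\infty]$, integrals over $I\subset\oR$ being taken over $I\cap\RR$.
A point of $\oR$ is \emph{regular} if it has a neighborhood $I$ such that $u(t)$ converges in $L^2(I)$ as $t\uparrow T$.
The \emph{blow-up set} $\Sigma$ is the closed set of the points which are not regular.

\begin{theorem}[Structure of the blow-up set]\label{th:1}
Let $u$ be any blow-up solution of \eqref{gkdv}.
\begin{enumerate}
\item A point belongs to $\Sigma$ if and only if each of its neighborhoods $I$ satisfies
\[
\limsup_{t\uparrow T}\int_Iu^2(t)\geq\mu_Q .
\]
\item The set $\Sigma$ has $N$ connected components $\Sigma_1,\dots,\Sigma_N$, with $1\le N\le M/\mu_Q$.
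There exist $u^\star\in L^2(\RR\setminus\Sigma)$ and $\mu_1,\dots,\mu_N\geq\mu_Q$ such that $u(t)\to u^\star$ in $L^2$ outside any neighborhood of $\Sigma$, and
\begin{equation}\label{muj}
\lim_{t\uparrow T}\int_Iu^2(t)=\mu_j+\int_{I\setminus\Sigma}(u^\star)^2
\end{equation}
for any open interval $I\supset\Sigma_j$ of $\oR$ whose closure meets no other component.
\end{enumerate}
\end{theorem}

The second result says when the blowup takes place at finite points. Set
\[
A(t)=\int_0^t\|u_x(t')\|_{L^2}^2\,dt' .
\]

\begin{theorem}[Finite point blowup]\label{th:2}
For any blow-up solution of \eqref{gkdv}, the following are equivalent:
\[
\textnormal{(a)}\ +\infty\notin\Sigma;\qquad\textnormal{(b)}\ A(T)<\infty;\qquad\textnormal{(c)}\ \Sigma=\{x_1,\dots,x_N\}\subset\RR .
\]
When they hold, in the sense of measures,
\begin{equation}\label{dirac}
u^2(t)\rightharpoonup(u^\star)^2+\sum_{j=1}^N\mu_j\delta_{x_j}\quad\mbox{as $t\uparrow T$}.
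\end{equation}
When they fail, for any $\delta\in(0,1)$ there exists $\eta>0$, depending only on $\delta$, such that
\begin{equation}\label{escape}
\liminf_{t\uparrow T}\int_{x>\frac{2-\delta}MA(t)}u^2(t,x)\,dx\geq\eta .
\end{equation}
\end{theorem}

The third result is a quantization property at infinity. The total mass is still arbitrary.

\begin{theorem}[Quantization at infinity]\label{th:3}
Let $u$ be a blow-up solution of \eqref{gkdv} with $+\infty\in\Sigma$. Assume that for some regular point $R\in\RR$,
\[
\lim_{t\uparrow T}\int_R^\infty u^2(t)<2\mu_Q .
\]
Then $\Sigma\cap[R,+\infty]=\{+\infty\}$, and the mass concentrated at $+\infty$ is exactly $\mu_Q$. Moreover, there exist $\iota(t)\in\{\pm1\}$, $\lambda(t)\to0$ and $\sigma(t)\to+\infty$ such that
\[
u(t)-\frac{\iota(t)}{\lambda^{\frac12}(t)}Q\Big(\frac{\cdot-\sigma(t)}{\lambda(t)}\Big)\to u^\star\quad\mbox{in $L^2(R,\infty)$ as $t\uparrow T$.}
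\]
\end{theorem}

\begin{remark}
If $\|u_x(t)\|_{L^2}$ is comparable to $(T-t)^{-\nu}$, then by Theorem~\ref{th:2} the blow-up set is a finite subset of $\RR$ exactly when $\nu<\frac12$. Thus the threshold observed in \cite{MP1} for one bubble governs all solutions.
Theorem~\ref{th:2} also shows that no solution blows up at $-\infty$, or on a whole interval, without blowing up at $+\infty$.
\end{remark}

\begin{remark}
The constants are optimal. The solutions of \cite{MMR1,MP1} concentrate exactly the mass $\mu_Q$. For the minimal mass solution \cite{MMR2}, the bubble is located at $\sigma(t)\sim2A(t)/\mu_Q$, so the number $2$ in \eqref{escape} cannot be increased. The two-bubble solutions of \cite{CM} send the mass $2\mu_Q$ to infinity, so the bound in Theorem~\ref{th:3} cannot be relaxed.
\end{remark}

\begin{remark}
These results fall short of a complete classification in three respects.
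We do not prove that the masses $\mu_j$ at finite points are quantized.
We do not describe the profile at infinity when the mass there is at least $2\mu_Q$.
When $+\infty\in\Sigma$, we do not exclude, outside the region covered by Theorem~\ref{th:3}, that some component is a nontrivial interval, swept back and forth by a bubble.
\end{remark}

\subsection{Comparison with NLS}
For the mass critical nonlinear Schr\"odinger equation, Merle and Rapha\"el \cite{MR} conjectured that any blow-up solution converges strongly outside finitely many points, at which it concentrates Dirac masses bounded below by the ground state mass.
Theorem~\ref{th:2} shows that for gKdV this picture holds if and only if $A(T)<\infty$. Theorem~\ref{th:1} is what remains of it in general.

\subsection{Sketch of the proof}
The first ingredient is a local form of the scattering theorem of \cite{ZLL}: a solution whose mass on an interval stays below $\mu_Q$ has bounded critical norms inside that interval, whatever happens outside (Proposition~\ref{pr:local}).
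A cut-off produces an error of order five in a norm which is not known to be finite, so a direct bootstrap does not close.
We count instead the time intervals needed to make the critical norm bounded. This number satisfies a linear inequality on nested space intervals, to which the iteration scheme of Giaquinta and Giusti \cite{GG} applies.

The second ingredient is a pair of virial estimates with weights depending on the cumulative mass $\theta(t,x)=\int_x^\infty u^2$.
Formally, $\frac d{dt}\int xu^2=2\int u_x^2-10E$. This identity requires a first moment, and it does not say which part of the mass moves.
A Hardy inequality in the variable $\theta$ allows us to remove the two tails at an arbitrarily small cost (Lemma~\ref{le:drift}), which gives Theorem~\ref{th:2}.
For a mass in $(\mu_Q,2\mu_Q)$, an explicit weight shows that the middle of the mass runs away from its rear end (Lemma~\ref{le:spread}). By Proposition~\ref{pr:local}, the rear end is then unable to reach $+\infty$, which gives Theorem~\ref{th:3}.

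The use of the cumulative mass as a variable is not new: see Benguria and Loss \cite{BL} in connection with \eqref{GN}, and \cite{ZLL} for a virial estimate below $\mu_Q$. Centers of mass were used for gKdV by Tao \cite{Tao}.
The weight of Lemma~\ref{le:spread} is a nonlinear counterpart of the functional built on a primitive of $\frac12Q+xQ'$ in \cite{BSS,MM00}, and the localized mass and energy estimates follow \cite{Kato,MM00,Me}.

\subsection{Notation}
For a set $I\subset\RR$ and a time interval $J$, we write
\[
\|u\|_{S(I\times J)}=\Big(\int_I\Big(\int_J|u|^{10}dt\Big)^{\frac12}dx\Big)^{\frac15},\qquad\|u\|_{S(J)}=\|u\|_{S(\RR\times J)} .
\]
Note that $\|u^5\|_{L^1_x(I)L^2_t(J)}=\|u\|_{S(I\times J)}^5$.
We write $a\lesssim b$ for $a\le Cb$, where the dependence of $C$ is specified in each proof.

\section{Preliminaries}

\subsection{Results from the literature}
We use the following facts.

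\smallskip

\noindent\emph{Local theory} (\cite{KPV,KKSV}; see also \cite[Section 2.1]{ZLL}).
If $v_t+v_{xxx}=G_x+H$ on $J\ni t_0$, then
\begin{equation}\label{linear}
\|v\|_{L^\infty_t(J)L^2_x}+\|v\|_{S(J)}\lesssim\|v(t_0)\|_{L^2}+[G,H]_J,
\end{equation}
where the constant is universal and
\[
[G,H]_J=\|G\|_{L^1_xL^2_t(J)}+\|H\|_{L^1_t(J)L^2_x}.
\]
On compact time intervals, an $H^1$ solution of \eqref{gkdv} has finite $S$ norm and is the limit in $\cC(J,H^1)$ of $H^\infty$ solutions.
Data in a bounded set of $H^1$ have a common existence interval, on which the $S$ norms are bounded.
A blow-up solution satisfies $\|u\|_{S([0,T))}=\infty$.

\smallskip

\noindent\emph{Scattering below the soliton mass} \cite[Theorem 1.5]{ZLL}.
For any $m<\mu_Q$ there exists $C_{\rm sc}(m)$ such that any solution $U$ of \eqref{gkdv} with mass at most $m$ is global and satisfies
\begin{equation}\label{scat}
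\|U\|_{S(\RR)}\le C_{\rm sc}(m).
\end{equation}

\noindent\emph{Stability} (\cite[Lemma 2.3]{ZLL}; see also \cite{KKSV}).
For any $B>0$ there exist $\gamma_0,C_0>0$ with the following property. Let $v\in\cC(J,L^2)$ satisfy $\|v\|_{S(J)}\le B$ and
\begin{equation}\label{forced}
v_t+(v_{xx}+v^5)_x=G_x+H
\end{equation}
with $[G,H]_J\le\gamma_0$. Then the solution $U$ of \eqref{gkdv} with $U(t_0)=v(t_0)$, $t_0\in J$, exists on $J$, and $\|U-v\|_{S(J)}\le C_0[G,H]_J$.

\smallskip

\noindent\emph{Compactness of optimizing sequences for \eqref{GN}} (see \cite{We86} and \cite[Lemma 1]{Me}).
For any $\alpha>0$ there exists $\delta>0$ such that, if $v\in H^1\setminus\{0\}$ satisfies $\int v^2\le\mu_Q+\delta$ and $E(v)\le\delta\int v_x^2$, then for some $\iota\in\{\pm1\}$ and $\sigma\in\RR$,
\begin{equation}\label{var}
\big\|v-\iota\lambda^{-\frac12}Q\big((\cdot-\sigma)/\lambda\big)\big\|_{L^2}\le\alpha,\qquad\lambda=\|Q'\|_{L^2}/\|v_x\|_{L^2}.
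\end{equation}

We need the stability statement with the bound assumed on the exact solution.

\begin{lemma}\label{le:stab}
For any $B_0>0$ there exists $\gamma>0$ with the following property.
Let $J=[t_0,t_1]$ and let $v\in\cC(J,L^2)$, with $\|v\|_{S(J)}<\infty$, solve \eqref{forced} with $[G,H]_J\le\gamma$.
If the solution $U$ of \eqref{gkdv} with $U(t_0)=v(t_0)$ exists on $J$ and $\|U\|_{S(J)}\le B_0$, then $\|v\|_{S(J)}\le B_0+1$.
\end{lemma}
\begin{proof}
Take $\gamma_0$, $C_0$ for $B=B_0+1$, and $\gamma=\min(\gamma_0,\frac1{2C_0})$. The function $t\mapsto\|v\|_{S([t_0,t])}$ is continuous and vanishes at $t_0$. As long as it is at most $B_0+1$, it is at most $B_0+\frac12$.
\end{proof}

\subsection{Localization}
Smooth solutions of \eqref{gkdv} satisfy
\begin{equation}\label{flux}
(u^2)_t+\Big((u^2)_{xx}-3u_x^2+\frac53u^6\Big)_x=0 .
\end{equation}
By approximation, $H^1$ solutions satisfy Kato's identity: for $\varphi\in\cC^3$ bounded with its derivatives,
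\begin{equation}\label{kato}
\frac d{dt}\int u^2\varphi=-3\int u_x^2\varphi'+\int u^2\varphi'''+\frac53\int u^6\varphi' .
\end{equation}

Let $I$ be a bounded interval. We have
\begin{equation}\label{sob}
\|u\|_{L^\infty(I)}^2\le|I|^{-1}M+2M^{\frac12}\|u_x\|_{L^2(I)} .
\end{equation}
Let $K\subset I$, and let $\chi:\RR\to[0,1]$ be smooth, with values in $\{0,1\}$ outside $K$.
Then $v=\chi u$ solves \eqref{forced} with
\begin{equation}\label{GH}
G=(\chi^5-\chi)u^5+3\chi'u_x,\qquad H=\chi'u^5+\chi'''u .
\end{equation}
Set $\varpi(I,J)=\int_J\big(1+\|u_x\|_{L^2(I)}^2\big)dt$. By the Cauchy-Schwarz inequality for $\chi'u_x$, and by \eqref{sob} for $\chi'u^5$,
\begin{equation}\label{est:GH}
[G,H]_J\le\|u\|_{S(K\times J)}^5+C\big(\|\chi'\|_{L^\infty}+\|\chi'''\|_{L^\infty}\big)\big(\varpi(I,J)^{\frac12}+\varpi(I,J)\big),
\end{equation}
where $C$ depends only on upper bounds for $M$, $|I|$ and $|I|^{-1}$.

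\section{Local bounds below the soliton mass}

\begin{proposition}\label{pr:local}
Let $0<m<\mu_Q$ and $M>0$. There exists $C=C(m,M)$ with the following property.
Let $u$ be an $H^1$ solution of \eqref{gkdv} with mass $M$ on a compact interval $J_0$ with $|J_0|\le1$, such that
\[
\sup_{t\in J_0}\int_{-3}^3u^2(t,x)\,dx\le m .
\]
Then
\begin{equation}\label{local}
\|u\|_{S((-1,1)\times J_0)}+\int_{J_0}\int_{-1}^1u_x^2\le C,\qquad\int_{J_0}\int_{-1}^1u^6\le C|J_0|^{\frac14} .
\end{equation}
\end{proposition}

\begin{proof}
All constants in this proof depend only on $m$ and $M$. Let $B=C_{\rm sc}(m)+1$, and let $\gamma$ be given by Lemma~\ref{le:stab} for $B_0=C_{\rm sc}(m)$.

For $r\in[1,2]$, let $I_r=(-r,r)$. Let $n(r)\geq1$ be the least number of intervals $J$ in a subdivision of $J_0$ such that $\|u\|_{S(I_r\times J)}\le B$ on each of them. Set
\[
F(r)=\int_{J_0}\int_{I_r}u_x^2,\qquad Y(r)=n(r)+F(r).
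\]
These functions are nondecreasing. They are finite, since $u\in\cC(J_0,H^1)$ and $\|u\|_{S(J_0)}<\infty$.

\smallskip

\noindent\emph{Estimate for the potential energy.}
Let $J$ be an interval of an optimal subdivision for $r$, and $F_J=\int_J\int_{I_r}u_x^2$. By \eqref{sob},
\[
\sup_{x\in I_r}\int_Ju^2(t,x)\,dt\lesssim|J|^{\frac12}(|J|+F_J)^{\frac12}.
\]
H\"older's inequality in time gives
\[
\int_{I_r}\int_Ju^6\le\|u\|_{S(I_r\times J)}^5\sup_{x\in I_r}\|u(\cdot,x)\|_{L^2(J)}\lesssim|J|^{\frac14}(|J|+F_J)^{\frac14}.
\]
Summing over the $n(r)$ intervals with H\"older's inequality, we find
\begin{equation}\label{L6}
\int_{J_0}\int_{I_r}u^6\lesssim|J_0|^{\frac14}\,n(r)^{\frac12}(1+F(r))^{\frac14}\lesssim|J_0|^{\frac14}\,Y(r)^{\frac34}.
\end{equation}

\noindent\emph{Estimate for $F$.}
Let $1\le r<r'\le2$. Choose $\varphi$ with $0\le\varphi\le4$ and $0\le\varphi'\le1$, such that $\varphi'=1$ on $I_r$, $\varphi'=0$ outside $I_{r'}$, and $|\varphi'''|\lesssim(r'-r)^{-2}$. Integrating \eqref{kato} over $J_0$ and using \eqref{L6}, we obtain
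\begin{equation}\label{estF}
F(r)\lesssim(r'-r)^{-2}\,Y(r')^{\frac34}.
\end{equation}

\noindent\emph{Estimate for $n$.}
Group the intervals of an optimal subdivision for $r'$ in blocks of at most four consecutive intervals. This gives at most $\frac14n(r')+1$ blocks, and on each block $J$, $\|u\|_{S(I_{r'}\times J)}\le4B$.
Let $c\in(0,1)$ be a small constant. Adding at most $c^{-1}(r'-r)^{-6}(1+F(r'))$ division points, we may also assume that each interval $J$ of the subdivision satisfies
\[
\varpi(I_{r'},J)\le c\,(r'-r)^6 .
\]
Fix such an interval $J$. Fix an integer $k_0\geq2(4B)^5/\gamma$ and let $h=(r'-r)/k_0$.
The quantity $\|u\|_{S(K\times J)}^5$ is additive in $K$. Hence one of the sets
\[
K=\{r+(k-1)h<|x|<r+kh\},\qquad1\le k\le k_0,
\]
satisfies $\|u\|_{S(K\times J)}^5\le\frac\gamma2$.
Take $\chi$ equal to $1$ for $|x|\le r+(k-1)h$ and to $0$ for $|x|\geq r+kh$, with $|\chi'|+|\chi'''|\lesssim(r'-r)^{-3}$.
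By \eqref{est:GH}, the function $v=\chi u$ solves \eqref{forced} with $[G,H]_J\le\frac\gamma2+Cc^{\frac12}\le\gamma$, provided that $c$ is fixed small enough.
The mass of $v(t)$ is at most $m$. Therefore \eqref{scat} and Lemma~\ref{le:stab} give
\[
\|u\|_{S(I_r\times J)}\le\|v\|_{S(J)}\le B .
\]
We have proved that
\begin{equation}\label{estn}
n(r)\le\tfrac14n(r')+C(r'-r)^{-6}(1+F(r')).
\end{equation}

\noindent\emph{Iteration.}
Let $1\le r<r''\le2$ and $r'=\frac12(r+r'')$. We use \eqref{estn} for $(r,r')$, then \eqref{estF} for $(r',r'')$, and Young's inequality:
\[
Y(r)\le\tfrac14Y(r'')+C(r''-r)^{-8}Y(r'')^{\frac34}\le\tfrac12Y(r'')+C(r''-r)^{-32}.
\]
Let $\tau\in(0,1)$ be defined by $\tau^{32}=\frac34$, and $r_k=2-\tau^k$. By induction,
\[
Y(1)\le2^{-k}Y(2)+C\sum_{j<k}\big(\tfrac23\big)^j .
\]
Since $Y(2)<\infty$, letting $k\to\infty$ gives $Y(1)\lesssim1$. Now \eqref{local} follows from $\|u\|_{S(I_1\times J_0)}\le Bn(1)$ and \eqref{L6}.
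\end{proof}

\section{Virial estimates in the mass variable}

\subsection{The identity}
For $v\in H^1$ and $\psi\in\cC^1$, we set
\[
\theta(x)=\int_x^\infty v^2,\qquad\cJ_\psi(v)=\int\Big(-3\psi(\theta)v_x^2+2\psi'(\theta)v^3v_x+\frac53\psi(\theta)v^6\Big).
\]
Let $u$ be an $H^1$ solution with mass $M$, and let $\theta(t,x)$ be associated with $u(t)$. For $0<s<M$, define
\[
X(t,s)=\max\{x:\theta(t,x)=s\},
\]
so that $\theta(t,x)\geq s$ if and only if $x\le X(t,s)$.

\begin{lemma}\label{le:id}
Let $\psi\in\cC^1$ be compactly supported in $(0,M)$, and let $\Psi(s)=\int_0^s\psi$. Then
\begin{equation}\label{virial}
\cX(t)=\int\big(\Psi(\theta(t,x))-\Psi(M)\ONE_{x<0}\big)dx\qquad\mbox{satisfies}\qquad\frac{d\cX}{dt}=\cJ_\psi(u(t)).
\end{equation}
\end{lemma}
\begin{proof}
The integrand vanishes for large $|x|$, uniformly when $u(t)$ varies in a compact set of $L^2$ with mass close to $M$.
For smooth solutions, \eqref{flux} gives $\theta_t=(u^2)_{xx}-3u_x^2+\frac53u^6$. Since $\theta_x=-u^2$, we have $\int\psi(\theta)(u^2)_{xx}=2\int\psi'(\theta)u^3u_x$, and \eqref{virial} follows.
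Both sides of the time integrated identity pass to the limit in $\cC(J,H^1)$.
\end{proof}

\subsection{Removing the tails}
Fix a smooth function $\kappa:\RR\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $\mu\geq1$ and $0<\epsilon<\frac14$, let
\[
\zeta_\epsilon(s)=\kappa\Big(\frac{\log\min(s,\mu-s)}{\log\epsilon}\Big)\quad\mbox{for $0<s<\mu$},\qquad\zeta_\epsilon(s)=0\quad\mbox{otherwise}.
\]
This function is smooth, symmetric about $\frac\mu2$, equal to $1$ on $[\epsilon,\mu-\epsilon]$ and supported in $[\epsilon^2,\mu-\epsilon^2]$.

\begin{lemma}\label{le:cut}
Let $v\in H^1$ with $\int v^2\le\mu+\epsilon^2$, and let $\Omega_\epsilon=\{x:\theta(x)\notin[\epsilon,\mu-\epsilon]\}$. Then, with a universal constant,
\[
\int_{\Omega_\epsilon}\big(|v^3v_x|+v^6\big)+\int|\zeta_\epsilon'(\theta)v^3v_x|\lesssim\frac1{|\log\epsilon|}\int v_x^2 .
\]
\end{lemma}
\begin{proof}
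For $\beta>0$, an integration by parts gives
\[
\int\frac{v^6}{(\theta+\beta)^2}=\int v^4\Big(\frac1{\theta+\beta}\Big)_x=-4\int\frac{v^3v_x}{\theta+\beta}.
\]
By the Cauchy-Schwarz inequality and $\beta\downarrow0$, we get $\int v^6\theta^{-2}\le16\int v_x^2$.
By reflection, the same holds with $\theta$ replaced by $\int_{-\infty}^xv^2$, which is at most $\mu+\epsilon^2-\theta$. Hence
\[
\int\frac{v^6}{d^2}\le32\int v_x^2,\qquad\mbox{where }d=\min(\theta,\mu+\epsilon^2-\theta).
\]
On $\Omega_\epsilon$ we have $d\le2\epsilon$. Where $\zeta_\epsilon'(\theta)\neq0$, we have $\min(\theta,\mu-\theta)\geq\frac d2$, and so $|\zeta_\epsilon'(\theta)|\lesssim(|\log\epsilon|\,d)^{-1}$. The lemma follows from the Cauchy-Schwarz inequality.
\end{proof}

\begin{lemma}[Drift]\label{le:drift}
For any $\delta>0$ there exists $\epsilon\in(0,\frac14)$, depending only on $\delta$, such that for any $v\in H^1$ with $\mu=\int v^2\geq1$,
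\[
\cJ_{\zeta_\epsilon}(v)+10E(v)\geq(2-\delta)\int v_x^2 .
\]
\end{lemma}
\begin{proof}
The left-hand side is
\[
\int\big(5-3\zeta_\epsilon(\theta)\big)v_x^2+2\int\zeta_\epsilon'(\theta)v^3v_x-\frac53\int\big(1-\zeta_\epsilon(\theta)\big)v^6 .
\]
The first term is at least $2\int v_x^2$, and the other two are estimated by Lemma~\ref{le:cut}.
\end{proof}

\subsection{A weight for masses between one and two solitons}

\begin{lemma}[Spreading]\label{le:spread}
Let $\mu\in(\mu_Q,2\mu_Q)$. There exist $\epsilon,c,\Lambda>0$ with $\frac\mu2+\epsilon^2<\mu_Q$, and $\psi\in\cC^1$ supported in $[\epsilon^2,\mu-\epsilon^2]$, such that the following hold.
\begin{enumerate}
\item The function $\Psi(s)=\int_0^s\psi$ satisfies $\Psi\le0$ on $[0,\frac\mu2]$, and $\Psi(\mu)=0$.
\item For any $v\in H^1$ with $\int v^2\le\mu+\epsilon^2$,
\[
\cJ_\psi(v)+6\Lambda E(v)\geq c\int v_x^2 .
\]
\end{enumerate}
\end{lemma}

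\begin{proof}
Let $\omega=2/\sqrt3$, so that $\omega\mu_Q=\pi$ and $\frac{\omega\mu}2\in(\frac\pi2,\pi)$. For $z_0>0$ small, set $L=z_0+\frac{\omega\mu}2\in(\frac\pi2,\pi)$.

\smallskip

\noindent\emph{An explicit function.} For $z\in(0,L]$, define
\[
h(z)=\frac{\cos z}{\sqrt{\sin z}},\qquad k(z)=\frac{\cos z\sqrt{\sin z}}{1+\sin^2z},\qquad\Phi(z)=k(L)-\int_z^L\frac{dz'}{2\sqrt{\sin z'}},\qquad P=1+h\Phi .
\]
Direct computations give
\[
h'=-\frac{1+\sin^2z}{2\sin^{3/2}z},\qquad h''+\frac32(\cot z)h'+h=0,\qquad(\Phi-k)'=\frac{4\sin^{3/2}z}{(1+\sin^2z)^2},
\]
and then
\begin{equation}\label{P}
P'=h'(\Phi-k),\qquad P''+\frac32(\cot z)P'+P=0,\qquad P=\big(2\sqrt{\sin z}\;\Phi\big)' .
\end{equation}
Since $\Phi-k$ is increasing and vanishes at $L$, the function $P$ is increasing on $(0,L]$, and $P'(L)=0$. Let
\[
\Lambda_0=P(L)=1+\frac{\cos^2L}{1+\sin^2L}>0,\qquad W=\Lambda_0-P\geq0 .
\]
By \eqref{P},
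\[
\int_{z_0}^LP=2\sqrt{\sin L}\;k(L)-2\sqrt{\sin z_0}\;\Phi(z_0).
\]
As $z_0\downarrow0$, the last term tends to $0$, while $k(L)$ tends to a negative limit because $\frac{\omega\mu}2\in(\frac\pi2,\pi)$. We fix $z_0$ such that $\int_{z_0}^LP<0$.

\smallskip

\noindent\emph{A perfect square.} For $s\le\frac\mu2$ such that $z=z_0+\omega s>0$, set
\[
\psi_0(s)=P(z),\qquad g(s)=-\frac\omega2P'(z)+\frac{3\omega}4W(z)\cot z .
\]
Extend $\psi_0$ as an even function and $g$ as an odd function about $s=\frac\mu2$. Since $\psi_0'(\frac\mu2)=g(\frac\mu2)=0$, both extensions are of class $\cC^1$ on a neighborhood of $[0,\mu]$.
For $s\le\frac\mu2$, using $\omega^2=\frac43$ and the equation of $P$ in \eqref{P}, we have
\begin{gather*}
2\psi_0'+4g=3\omega W\cot z,\\
\frac53\psi_0-\Lambda_0-g'=\frac53P-\Lambda_0+\frac23\Big(P''+\frac32(\cot z)P'\Big)+\frac W{\sin^2z}=W\cot^2z .
\end{gather*}
Thus, for all real numbers $a$ and $b$,
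\begin{equation}\label{square}
3(\Lambda_0-\psi_0)a^2+(2\psi_0'+4g)ab+\Big(\frac53\psi_0-\Lambda_0-g'\Big)b^2=3W\Big(a+\frac\omega2(\cot z)\,b\Big)^2\geq0 .
\end{equation}
By symmetry, changing $b$ into $-b$, the left-hand side is also nonnegative for $s\geq\frac\mu2$.

\smallskip

\noindent\emph{Definition of $\psi$.} For $\epsilon$ small, let
\[
c_\epsilon=-\frac{\int\psi_0\zeta_\epsilon}{\int\zeta_\epsilon},\qquad\psi=(\psi_0+c_\epsilon)\zeta_\epsilon,\qquad\Lambda=\Lambda_0+\frac43c_\epsilon .
\]
As $\epsilon\to0$, $c_\epsilon$ tends to $c_0=-\frac1\mu\int_0^\mu\psi_0$, which is positive by the choice of $z_0$.
The function $\psi$ is symmetric about $\frac\mu2$ and has zero integral, so $\Psi(\frac\mu2)=\Psi(\mu)=0$. On $[0,\frac\mu2]$, the function $\psi_0$ is increasing, so $\psi$ is first nonpositive and then nonnegative. This proves (i).

\smallskip

\noindent\emph{Proof of \textnormal{(ii)}.} We add the quantity $\int(g(\theta)v^4)_x=\int\big(4g(\theta)v^3v_x-g'(\theta)v^6\big)$, which is zero. This gives $\cJ_\psi(v)+6\Lambda E(v)=\int D$, where
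\[
D=3(\Lambda-\psi)v_x^2+(2\psi'+4g)v^3v_x+\Big(\frac53\psi-\Lambda-g'\Big)v^6
\]
and the coefficients are evaluated at $\theta(x)$.
Outside $\Omega_\epsilon$, we have $\psi=\psi_0+c_\epsilon$ and $\psi'=\psi_0'$. Hence \eqref{square} with $(a,b)=(v_x,v^3)$ yields
\[
D\geq c_\epsilon v_x^2+\frac{c_\epsilon}3v^6 .
\]
On $\Omega_\epsilon$, we have $\Lambda-\psi\geq\min(\Lambda,\Lambda-\psi_0-c_\epsilon)\geq\frac13c_\epsilon$, so that
\[
D\geq c_\epsilon v_x^2-C\big(|v^3v_x|+v^6+|\zeta_\epsilon'(\theta)v^3v_x|\big),
\]
with $C$ independent of $\epsilon$. By Lemma~\ref{le:cut}, (ii) holds with $c=\frac12c_0$ when $\epsilon$ is small enough.
\end{proof}

\section{Proof of Theorems \ref{th:1} and \ref{th:2}}

From now on, $u$ is a blow-up solution, and constants may depend on $u$.

\subsection{Regular points}

\begin{lemma}\label{le:reg}
Let $I$ be an open interval of $\oR$ such that $\limsup_{t\uparrow T}\int_Iu^2(t)<\mu_Q$.
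Then every point of $I$ is regular and has a neighborhood $V$ such that $\|u\|_{S(V\times[0,T))}<\infty$.
Moreover, for every compact interval $K\subset I\cap\RR$,
\begin{equation}\label{Kbound}
\|u\|_{S(K\times[0,T))}+\int_0^T\int_K\big(u_x^2+u^6\big)<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Fix $m<\mu_Q$ such that $\int_Iu^2(t)\le m$ for $t$ close to $T$.
Let $x_0\in I\cap\RR$, and let $\lambda>0$ be such that $[x_0-3\lambda,x_0+3\lambda]\subset I$.
After translation and scaling, Proposition~\ref{pr:local} applies on $[t_0,t]$ for some $t_0\geq T-\lambda^3$ and all $t\in(t_0,T)$, with a constant independent of $t$.
This gives \eqref{Kbound} near $x_0$, and then for any $K$ by compactness.

Let $x_0\in I$. We choose a cut-off function $\chi$ supported in $I$ and equal to $1$ near $x_0$, with values in $\{0,1\}$ outside a compact interval $K\subset I\cap\RR$. If $x_0$ is finite, we take $\chi$ supported in $K$.
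Let $v=\chi u$, and let $G$, $H$ be as in \eqref{GH}. By \eqref{est:GH}, \eqref{Kbound} and dominated convergence,
\begin{equation}\label{GHsmall}
[G,H]_{[t,T)}\to0\quad\mbox{as $t\uparrow T$}.
\end{equation}
We claim that $\|v\|_{S([0,T))}<\infty$. If $x_0$ is finite, this is part of \eqref{Kbound}. If $x_0=\pm\infty$, it follows from \eqref{scat}, \eqref{GHsmall} and Lemma~\ref{le:stab}, since the mass of $v(t)$ is at most $m$ for $t$ close to $T$.

Now \eqref{linear} gives, for $t<t'<T$,
\[
\big\|e^{t'\partial_x^3}v(t')-e^{t\partial_x^3}v(t)\big\|_{L^2}\lesssim\|v\|_{S([t,T))}^5+[G,H]_{[t,T)},
\]
and the right-hand side tends to $0$ as $t\uparrow T$. Hence $v(t)$ converges in $L^2$, and $x_0$ is regular.
\end{proof}

\subsection{Proof of Theorem \ref{th:1}}
A regular point has neighborhoods on which the limit of the mass is arbitrarily small. Together with Lemma~\ref{le:reg}, this proves (i).
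It also shows that \eqref{Kbound} holds on every compact interval $K\subset\RR\setminus\Sigma$.

If $\Sigma$ were empty, Lemma~\ref{le:reg} and the compactness of $\oR$ would give $\|u\|_{S([0,T))}<\infty$, which is impossible for a blow-up solution.
The local limits of $u(t)$ define a function $u^\star\in L^2(\RR\setminus\Sigma)$. By compactness, $u(t)\to u^\star$ in $L^2$ outside any neighborhood of $\Sigma$.

Let $R\in\RR$ be regular, and let $\varphi$ increase from $0$ to $1$ in a small neighborhood of $R$. By \eqref{kato} and \eqref{Kbound}, $\int u^2(t)\varphi$ has a limit as $t\uparrow T$. Since $u(t)$ converges in $L^2$ near $R$, so does $\int_R^\infty u^2(t)$.
Therefore $\int_Iu^2(t)$ has a limit for each open interval $I$ of $\oR$ whose finite endpoints are regular. If $I$ meets $\Sigma$, this limit is at least $\mu_Q$, by Lemma~\ref{le:reg}.

Any $k$ distinct components of $\Sigma$ are separated by $k-1$ finite regular points. These points cut $\oR$ into $k$ intervals, each of which meets $\Sigma$. Conservation of mass gives $k\mu_Q\le M$.

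Finally, define $\mu_j$ by \eqref{muj}. It does not depend on $I$, because $u(t)\to u^\star$ in $L^2$ on the symmetric difference of two admissible intervals. Letting $I$ decrease to $\Sigma_j$, we obtain $\mu_j\geq\mu_Q$.

\subsection{Proof of Theorem \ref{th:2}}
Clearly (c) implies (a).

\smallskip

\noindent\emph{Proof that \textnormal{(b)} implies \textnormal{(c)}.}
By \eqref{kato} and \eqref{GN},
\begin{equation}\label{BV}
\int_0^T\Big|\frac d{dt}\int u^2\varphi\Big|\,dt\lesssim\big(\|\varphi'\|_{L^\infty}+\|\varphi'''\|_{L^\infty}\big)(1+A(T)).
\end{equation}
Thus $u^2(t)$ converges weakly to a finite measure $\nu$ as $t\uparrow T$.
Applying \eqref{BV} to $\varphi(x/\ell)$, where $\varphi=0$ on $[-1,1]$ and $\varphi=1$ outside $[-2,2]$, we find
\[
\sup_{t<T}\int_{|x|>2\ell}u^2(t)\to0\quad\mbox{as $\ell\to\infty$}.
\]
By Theorem~\ref{th:1} (i), the points $\pm\infty$ are regular, and so is any $x\in\RR$ with $\nu(\{x\})<\mu_Q$. Hence $\Sigma$ is a finite subset of $\RR$, and \eqref{dirac} follows from Theorem~\ref{th:1} (ii).

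\smallskip

\noindent\emph{Proof that $A(T)=\infty$ implies \eqref{escape}.}
Recall that $M\geq\mu_Q>1$. Take $\epsilon$ from Lemma~\ref{le:drift} applied with $\frac\delta2$, and let $\psi=\zeta_\epsilon$ with $\mu=M$. By \eqref{virial} and conservation of energy,
\[
\cX(t)\geq\cX(0)+\Big(2-\frac\delta2\Big)A(t)-10E(u_0)t\geq(2-\delta)A(t)
\]
for $t$ close to $T$.
On the other hand, $0\le\Psi\le\Psi(M)\le M$, and $\Psi(\theta(t,x))=0$ for $x\geq X(t,\epsilon^2)$. Hence
\[
\cX(t)\le\Psi(M)\int\big(\ONE_{x<X(t,\epsilon^2)}-\ONE_{x<0}\big)dx=\Psi(M)X(t,\epsilon^2).
\]
It follows that $X(t,\epsilon^2)\geq\frac{2-\delta}MA(t)$, which is \eqref{escape} with $\eta=\epsilon^2$.

Since $A(t)\to\infty$, \eqref{escape} prevents $u(t)$ from converging in $L^2$ near $+\infty$. So (a) implies (b), and the proof is complete.

\section{Proof of Theorem \ref{th:3}}

By Theorem~\ref{th:1} and the assumption, $\Sigma\cap[R,+\infty]$ consists of a single component $[x_1,+\infty]$, where $R<x_1\le+\infty$. Its mass $\mu$ belongs to $[\mu_Q,2\mu_Q)$.

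\subsection{Isolating the component}
Let $0<\beta<\frac14$, to be chosen later. Take $K=[y_1,y_2]\subset(R,x_1)$ such that $\int_{y_1}^{x_1}(u^\star)^2<\beta$. If $x_1=+\infty$, we may take $y_1$ as large as we wish.
By \eqref{muj}, there exists $t_0<T$ such that on $[t_0,T)$,
\begin{equation}\label{masses}
\int_Ku^2(t)<\beta,\qquad\theta(t,y_1)<\mu+\beta,\qquad\theta(t,y_2)>\mu-\beta .
\end{equation}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,y_1]$ and $\chi=1$ on $[y_2,\infty)$. Set $v=\chi u$.

\begin{lemma}\label{le:iso}
There exists $C>0$, which may depend on $\chi$, such that on $[t_0,T)$,
\begin{equation}\label{Ev}
E(v(t))\le C+2\beta^2\int v_x^2(t).
\end{equation}
Moreover, $\int_{t_0}^T\|v_x\|_{L^2}^2\,dt=\infty$, and $\|v_x(t)\|_{L^2}\to\infty$ as $t\uparrow T$.
\end{lemma}

\begin{proof}
Let $\varphi=\chi^2$ and $f=\sqrt{\varphi'}$. Since $\varphi'$ is nonnegative, smooth and supported in $K$, the function $f$ is Lipschitz.
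Let $e=\frac12u_x^2-\frac16u^6$ and $w=u_{xx}+u^5$. Smooth solutions satisfy $e_t+(u_xw_x-\frac12w^2)_x=0$, and so
\[
\frac d{dt}\int e\varphi=-\int f^2\Big(u_{xx}^2+\frac12w^2\Big)+5\int f^2u^4u_x^2+\frac12\int\varphi'''u_x^2 .
\]
Using $\int fu_x^2=-\int fuu_{xx}-\int f'uu_x$ and the first bound in \eqref{masses}, we have
\[
\|fuu_x\|_{L^\infty}\le\frac12\int|(fuu_x)_x|\le\int|fuu_{xx}|+\int|f'uu_x|\le\beta^{\frac12}\big(\|fu_{xx}\|_{L^2}+C\|u_x\|_{L^2(K)}\big).
\]
Therefore
\[
5\int f^2u^4u_x^2\le5\beta\|fuu_x\|_{L^\infty}^2\le10\beta^2\int f^2u_{xx}^2+C\int_Ku_x^2 .
\]
As $10\beta^2<1$, we obtain $\frac d{dt}\int e\varphi\le C\int_Ku_x^2$. The time integrated inequality extends to $u$ by approximation on compact time intervals, and \eqref{Kbound} yields $\int e(t)\varphi\le C$ on $[t_0,T)$.

Next,
\[
E(v)=\int e\varphi+\frac16\int_K(\chi^2-\chi^6)u^6-\frac12\int\chi\chi''u^2,\qquad\int\chi^2u_x^2=\int v_x^2+\int\chi\chi''u^2 .
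\]
Integrating $(\chi u^2)_x$ from $y_1$ gives $\|\chi u^2\|_{L^\infty(K)}\le C+2\beta^{\frac12}\|\chi u_x\|_{L^2}$. Thus
\[
\int_K\chi^2u^6\le\beta\|\chi u^2\|_{L^\infty(K)}^2\le C+8\beta^2\int v_x^2,
\]
and \eqref{Ev} follows.

Suppose that $\int_{t_0}^T\|v_x\|_{L^2}^2<\infty$. Then $u_x^2+u^6$ is integrable on $[t_0,T)\times(y_2,\infty)$, by \eqref{GN}. As in the proof of Theorem~\ref{th:2}, \eqref{kato} shows that $\sup_{t_0\le t<T}\theta(t,\ell)\to0$ as $\ell\to\infty$. So $+\infty$ is regular, a contradiction.

Last, suppose that $v(t_n)$ is bounded in $H^1$ for some sequence $t_n\uparrow T$. For $n$ large, the solutions of \eqref{gkdv} with data $v(t_n)$ at time $t_n$ exist on $[t_n,T]$, with bounded $S$ norms.
Since \eqref{GHsmall} holds for the present cut-off, Lemma~\ref{le:stab} gives $\|v\|_{S([t_n,T))}<\infty$ for $n$ large. As in the proof of Lemma~\ref{le:reg}, $v(t)$ converges in $L^2$, which again contradicts $+\infty\in\Sigma$.
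\end{proof}

\subsection{The mass is that of the soliton}
Assume for the sake of contradiction that $\mu>\mu_Q$. Let $\epsilon$, $c$, $\Lambda$, $\psi$ be given by Lemma~\ref{le:spread}, and set $m=\frac\mu2+\epsilon^2<\mu_Q$. Choose $\beta\le\epsilon^2$ such that $12\Lambda\beta^2\le\frac c2$.

\smallskip

\noindent\emph{The rear of the mass falls behind.}
Let $t\in[t_0,T)$. By \eqref{masses}, $\int v^2(t)\le\mu+\epsilon^2$.
For $x\le y_2$, the cumulative masses of both $u(t)$ and $v(t)$ exceed $\mu-\epsilon^2$, so they lie outside the support of $\psi$. For $x\geq y_2$, we have $u=v$. Hence $\cJ_\psi(u)=\cJ_\psi(v)$.
By \eqref{virial}, Lemma~\ref{le:spread} (ii) and \eqref{Ev},
\[
\frac{d\cX}{dt}\geq\frac c2\int v_x^2-C .
\]
By Lemma~\ref{le:iso}, $\cX(t)\to+\infty$ as $t\uparrow T$. Set
\[
X_1(t)=X\big(t,\tfrac\mu2\big),\qquad X_2(t)=X(t,\mu-\epsilon^2)\geq y_2 .
\]
By Lemma~\ref{le:spread} (i), $\Psi(M)=0$, $\Psi(\theta(t,x))=0$ for $x\le X_2(t)$, and $\Psi(\theta(t,x))\le0$ for $x\geq X_1(t)$. Thus $\cX\le\|\Psi\|_{L^\infty}(X_1-X_2)$, and so
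\begin{equation}\label{gap}
X_1(t)-X_2(t)\to+\infty\quad\mbox{as $t\uparrow T$}.
\end{equation}
By \eqref{masses}, we also have
\begin{equation}\label{behind}
\int_{y_1}^{X_1(t)}u^2(t)\le m .
\end{equation}
Since $X_1(t)\to+\infty$, \eqref{behind} and Theorem~\ref{th:1} (i) show that all finite points larger than $y_1$ are regular. Hence $x_1=+\infty$.

\smallskip

\noindent\emph{The rear of the mass cannot escape.}
Let $t_1\in[t_0,T)$ be such that $T-t_1\le1$ and $X_1-X_2\geq4$ on $[t_1,T)$. Fix a smooth nondecreasing function $\varphi$, with $\varphi=0$ on $(-\infty,-1]$ and $\varphi=1$ on $[0,\infty)$. For $x_0>y_2+3$, define
\[
\cM(t)=\int u^2(t,x)\varphi(x-x_0)\,dx\le\theta(t,x_0-1).
\]
We take $x_0$ so large that $\cM(t_1)<\mu-\epsilon^2$. Since the mass $\mu$ concentrates at $+\infty$, we have $\lim_{t\uparrow T}\cM(t)\geq\mu$.
Hence there is a last time $t_2\in(t_1,T)$ at which $\cM(t_2)=\mu-\epsilon^2$.

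For $t\in[t_2,T)$, we have $\theta(t,x_0-1)\geq\mu-\epsilon^2$. Thus $X_2(t)\geq x_0-1$ and $X_1(t)\geq x_0+3$, so that by \eqref{behind},
\[
\int_{x_0-3}^{x_0+3}u^2(t)\le m .
\]
Proposition~\ref{pr:local} and \eqref{kato} now give
\[
\epsilon^2\le\lim_{t\uparrow T}\cM(t)-\cM(t_2)\le C(T-t_2)+C\int_{t_2}^T\int_{x_0-1}^{x_0+1}u^6\le C(T-t_1)^{\frac14},
\]
where $C$ depends only on $m$, $M$ and $\varphi$. This is a contradiction if $t_1$ was chosen close enough to $T$. Therefore $\mu=\mu_Q$.

\subsection{Conclusion}
Since $+\infty\in\Sigma$, Theorem~\ref{th:2} provides a mass $\eta>0$ which escapes to $+\infty$. Take $\beta<\eta$. By \eqref{masses} and \eqref{escape}, for any finite $x_0>y_1$,
\[
\limsup_{t\uparrow T}\int_{y_1}^{x_0}u^2(t)\le\mu_Q+\beta-\eta<\mu_Q .
\]
By Theorem~\ref{th:1} (i), we obtain $x_1=+\infty$.

Let $\alpha>0$, and let $\delta$ be given by \eqref{var}. Take $\beta\le\min(\delta,\alpha^2)$ with $2\beta^2\le\frac\delta2$, and take $y_1\geq\alpha^{-1}$.
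By \eqref{masses} and Lemma~\ref{le:iso}, for $t$ close to $T$, the function $v(t)$ satisfies the assumptions of \eqref{var}, and the corresponding scale $\lambda$ is at most $\alpha$.
On $(R,\infty)$, we write
\[
u-u^\star-v=(1-\chi)(u-u^\star)-\chi u^\star .
\]
The first term tends to $0$ in $L^2(R,\infty)$, and the second one has norm at most $\alpha$. Thus, for $t$ close to $T$, there exist $\iota$, $\sigma$ and $\lambda\le\alpha$ such that
\[
\big\|u(t)-u^\star-\iota\lambda^{-\frac12}Q\big((\cdot-\sigma)/\lambda\big)\big\|_{L^2(R,\infty)}\le3\alpha .
\]
Since $v$ vanishes on $(-\infty,y_1]$, \eqref{var} forces $\sigma\geq y_1\geq\alpha^{-1}$ as soon as $\alpha^2<\frac12\mu_Q$.
A diagonal argument as $\alpha\to0$ completes the proof of Theorem~\ref{th:3}.

\end{document}
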